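\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\pbw}{pbw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\newcommand{\KK}{\Bbbk}
\newcommand{\Kb}{\overline{\Bbbk}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hU}{\widehat{\mathcal{U}}}
\newcommand{\hS}{\widehat{S}}
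\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Lt}{\otimes^{\mathrm{L}}}
\newcommand{\op}{\mathrm{op}}

\title[The isomorphism problem for solvable Lie algebras]{Tilting bimodules and the isomorphism problem for solvable Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite-dimensional solvable Lie algebra over a field of characteristic zero is determined by its universal enveloping algebra, regarded as an associative algebra, and even by the derived category of its modules. The same holds within the class of finitely generated Lie algebras with nilpotent derived subalgebra. It follows that the enveloping algebra of any finite-dimensional Lie algebra determines its largest solvable quotient.
\end{abstract}

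\maketitle

\tableofcontents

\section*{Introduction}

Let $\fg$ and $\fh$ be Lie algebras over a field $\KK$ of characteristic zero. An isomorphism of Hopf algebras $\cU\fg\cong\cU\fh$ restricts to an isomorphism $\fg\cong\fh$ between the primitive elements. The \emph{isomorphism problem}, which goes back at least to Bergman \cite{Bergman}, asks whether $\fg\cong\fh$ still holds when $\cU\fg$ and $\cU\fh$ are only isomorphic as associative algebras.

Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW} gave a positive answer for nilpotent Lie algebras. Their method passes through Koszul duality and recovers the pronilpotent completion of $\fg$. This completion retains very little of a solvable Lie algebra: it is the same for infinitely many non-isomorphic Lie algebras of dimension three (Example~\ref{ex:three}). As far as we know, the solvable case has remained open. It was known for the Lie algebras of dimension at most four and for special families, such as the metabelian Lie algebras whose derived subalgebra has codimension one \cite{CKL,VSU}.

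In this paper we settle the solvable case, in a stronger form.

\begin{thmA}
Let $\fg$ and $\fh$ be finite-dimensional Lie algebras over a field of characteristic zero, one of which is solvable. The following are equivalent:
\begin{itemize}
\item[(i)] the Lie algebras $\fg$ and $\fh$ are isomorphic;
\item[(ii)] the associative algebras $\cU\fg$ and $\cU\fh$ are isomorphic;
\item[(iii)] the algebras $\cU\fg$ and $\cU\fh$ are Morita equivalent;
\item[(iv)] the algebras $\cU\fg$ and $\cU\fh$ are derived equivalent.
\end{itemize}
\end{thmA}

The field is not assumed to be algebraically closed, and the Lie algebras are not assumed to be algebraic or to split over their nilradicals.

The derived subalgebra of a finite-dimensional solvable Lie algebra is nilpotent, and this is the property that the proof uses. Let $C_\fg\subset\cU\fg$ be the ideal generated by all commutators. Our second theorem applies, for instance, to all finitely generated metabelian Lie algebras.

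\begin{thmB}
Let $\fg$ and $\fh$ be finitely generated Lie algebras over a field of characteristic zero such that $[\fg,\fg]$ and $[\fh,\fh]$ are nilpotent. Then conditions \textup{(i)--(iv)} are equivalent to each other and to the following one:
\begin{itemize}
\item[(v)] there are algebra isomorphisms $\cU\fg/C_\fg^n\cong\cU\fh/C_\fh^n$, $n\geq1$, compatible with the projections.
\end{itemize}
\end{thmB}

Our argument is related to the work of Liao and Seol \cite{LS}. Following Keller \cite{Keller}, they compare the Hochschild complexes of two algebras by means of a bimodule. For the Koszul bimodule, this identifies the Hochschild cohomology of the \emph{uncompleted} algebra $\cU\fg$ with the direct-sum Hochschild cohomology of the Chevalley--Eilenberg algebra, and turns the Hochschild--Kostant--Rosenberg map of $\fg[1]$ into the symmetrization map $\pbw\colon S\fg\to\cU\fg$.

Two features of this picture have counterparts here. The first is that a Hochschild cocycle on one side of such a bimodule extends to the bimodule. In degree one, this puts a connection on every tilting bimodule between enveloping algebras, and leads to the implication (iv)$\Rightarrow$(v) (Section~\ref{sec:tilting}). The second is that the vector fields on $\fg[1]$, which govern the deformations of $\fg$, split off from the Hochschild cohomology before any completion is taken. The splitting is induced by the projection
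\[
\pi\colon\cU\fg\xrightarrow{\ \pbw^{-1}\ }S\fg\longrightarrow S^1\fg=\fg .
\]
We are therefore free to complete along an ideal other than the augmentation ideal, and we choose the ideal generated by the nilradical. Using $\pi$, we show that a filtered isomorphism of completed enveloping algebras yields an isomorphism of Lie algebras, provided that its associated graded map is linear (Section~\ref{sec:linear}). Both counterparts involve only low degrees, where we write them out, so our proofs do not rely on the theorems of \cite{LS}.

Two difficulties remain, neither of which occurs for nilpotent Lie algebras. One must recognize the ideal generated by the nilradical from the associative structure. One must also exclude graded isomorphisms whose coefficients are nonconstant polynomials in the elements of weight zero. We do this in Section~\ref{sec:nilradical}, by means of extensions between characters and of locally nilpotent derivations.

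The iteration in Section~\ref{sec:linear} is modeled on the gauge argument of \cite{CPRW}, which has antecedents in the work of Saleh \cite{Saleh} and in Richardson's tangent space argument \cite{Richardson}. For the augmentation ideal, the associated graded Lie algebra was recovered by Riley and Usefi \cite{RU}. The study of isomorphisms through locally ad-nilpotent elements goes back to Dixmier \cite{Dixmier}. By a different method, reduction modulo large primes, Tikaradze \cite{Tikaradze} showed that the derived category determines $\fg$ for a certain class of algebraic Lie algebras. The hypothesis on the characteristic cannot be removed, since there are nilpotent counterexamples in characteristics $2$ and $3$ \cite{SU}.

We do not settle the problem for Lie algebras with a nonzero Levi factor. For those we recover the largest solvable quotient (Corollary~\ref{cor:quotient}), and Remark~\ref{rem:levi} exhibits a step of our argument that fails.

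\subsection*{Notations and conventions}

The field $\KK$ has characteristic zero, and $\Kb$ is an algebraic closure. A bar denotes extension of scalars to $\Kb$. Associative algebras are unital, and all isomorphisms and equivalences are $\KK$-linear. Two algebras are derived equivalent if their derived categories of left modules are equivalent as triangulated categories.

We write $\fg'=[\fg,\fg]$, and $\gamma_1\fg=\fg$, $\gamma_{i+1}\fg=[\fg,\gamma_i\fg]$. The augmentation of $\cU\fg$ is denoted by $\varepsilon$. We have $C_\fg=\fg'\,\cU\fg$ and $\cU\fg/C_\fg=S(\fg/\fg')$. If $\fg$ is finitely generated, this is a polynomial ring in finitely many variables. Its $\Kb$-points are the \emph{characters} of $\fg$, that is, the linear maps $\lambda\colon\fg/\fg'\to\Kb$. The corresponding one-dimensional $\overline\fg$-module is denoted by $\Kb_\lambda$.

If $M$ is a finitely generated module over a polynomial ring $SL$, with $\dim L<\infty$, then $\Supp M$ is the set of linear maps $\lambda\colon L\to\Kb$ such that $\Kb_\lambda$ is a quotient of $\overline M$. By Nakayama's lemma, it is the zero set of $\Ann M$. Since radicals of ideals commute with the separable extension $\Kb/\KK$, the Nullstellensatz gives
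\begin{equation}\label{eq:null}
\{x\in\overline L\mid x\text{ vanishes on }\Supp M\}
=\Kb\otimes\{x\in L\mid x\text{ acts nilpotently on }M\}.
\end{equation}

\section{Tilting bimodules over enveloping algebras}\label{sec:tilting}

This section reduces derived equivalences to isomorphisms of the following kind.

\begin{definition}
A \textbf{tower isomorphism} from $\fg$ to $\fh$ is a family of algebra isomorphisms $\varphi_n\colon\cU\fg/C_\fg^n\to\cU\fh/C_\fh^n$, $n\geq1$, which commute with the projections.
\end{definition}

\begin{theorem}\label{thm:tilting}
Let $\fg$ and $\fh$ be finitely generated Lie algebras, with $\fh$ solvable. If $\cU\fg$ and $\cU\fh$ are derived equivalent, then there is a tower isomorphism from $\fg$ to $\fh$. Moreover, every finite-dimensional simple $\overline\fg$-module is one-dimensional.
\end{theorem}

Put $A=\cU\fg$ and $B=\cU\fh$. We use Rickard's theorem \cite{Rickard} in the following form. If two algebras $A$ and $B$ over a field are derived equivalent, then there are a complex $X$ of $A$-$B$-bimodules and a complex $Y$ of $B$-$A$-bimodules such that
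\begin{equation}\label{eq:inverse}
X\Lt_BY\cong A,\qquad Y\Lt_AX\cong B
\end{equation}
in the derived categories of bimodules. Such complexes, called \textbf{tilting bimodules}, are perfect on either side, and the action maps
\begin{equation}\label{eq:action}
A\to\RHom_{B^{\op}}(X,X),\qquad B\to\RHom_{A^{\op}}(Y,Y)
\end{equation}
are quasi-isomorphisms. We fix $X$ and $Y$ until the end of the section.

\subsection{Connections on a tilting bimodule}

\begin{lemma}\label{lem:connection}
The cohomology modules of $X\Lt_BB/C_\fh$ are finitely generated and projective over $B/C_\fh$. The same holds for $Y\Lt_AA/C_\fg$ over $A/C_\fg$.
\end{lemma}

\begin{proof}
The two statements have the same proof. Represent $X$, as a complex of right $B$-modules, by a bounded complex $(P,d)$ of finitely generated projective modules. Given a linear map $\lambda\colon\fh/\fh'\to\KK$, let $\partial$ be the derivation of $B$ such that $\partial x=\lambda(x)$ for $x\in\fh$. There is a $\KK$-linear map $\nabla\colon P\to P$ of degree zero satisfying
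\begin{equation}\label{eq:leibniz}
\nabla(\xi b)=\nabla(\xi)\,b+\xi\,\partial b,\qquad \xi\in P,\ b\in B.
\end{equation}
Indeed, on a free module one applies $\partial$ to each coordinate, and on a direct summand one composes with the projection. The commutator $[d,\nabla]$ is a $B$-linear cocycle of degree one. By \eqref{eq:action}, we have $\Ext^1_{B^{\op}}(X,X)=0$. Hence $[d,\nabla]=[d,s]$ for a $B$-linear map $s$ of degree zero. Replacing $\nabla$ by $\nabla-s$, we may assume that $\nabla$ commutes with $d$.

The derivation $\partial$ preserves $C_\fh$ and induces the constant vector field $\lambda$ on the polynomial ring $R=B/C_\fh$. Thus each cohomology module $H$ of $P/PC_\fh$ is a finitely generated $R$-module with an operator satisfying \eqref{eq:leibniz}. Choose a surjection $R^r\to H$. The operator lifts to an operator $\partial+T$ on $R^r$, where $T$ is a matrix, and the lift preserves the module of relations. By the Leibniz rule for determinants, the ideal generated by the minors of a given size of the relations is stable under $\partial$. This holds for all $\lambda$. In characteristic zero, an ideal of $R$ stable under all constant vector fields is $0$ or $R$. So every Fitting ideal of $H$ is $0$ or $R$, and $H$ is projective.
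\end{proof}

\begin{remark}
Extending $\partial$ to $\nabla$ is a one-sided, degree-one instance of the extension of Hochschild cocycles to a bimodule in \cite{Keller} and \cite[Theorem~A]{LS}. It is also the infinitesimal form of the rigidity of tilting complexes under connected groups of automorphisms; see \cite{HZS}.
\end{remark}

\subsection{Finite-dimensional modules}

The next argument is similar to the one showing that tilting bimodules over local rings are concentrated in one degree \cite{Yekutieli}.

\begin{lemma}\label{lem:rankone}
After shifting $X$ and $Y$ in opposite directions, the complexes $X\Lt_BB/C_\fh$ and $Y\Lt_AA/C_\fg$ are quasi-isomorphic to free right modules of rank one, over $B/C_\fh$ and $A/C_\fg$ respectively, placed in degree zero. Every finite-dimensional simple $\overline\fg$-module is one-dimensional.
\end{lemma}

\begin{proof}
Consider the mutually inverse equivalences $\Phi=\overline X\Lt_{\overline B}-$ and $\Psi=\overline Y\Lt_{\overline A}-$. As $X$ and $Y$ are perfect, both functors preserve the complexes with finite-dimensional total cohomology. By Lemma~\ref{lem:connection}, the complex $X\Lt_BB/C_\fh$ is a direct sum of shifted projective modules. Hence the number
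\[
d_i=\dim H^i(\Phi\Kb_\lambda)
\]
is the rank of its $i$-th cohomology module, and does not depend on the character $\lambda$. The $d_i$ are not all zero, because $\Phi$ is an equivalence. Let $p$ and $q$ be the smallest and the largest index with $d_i\neq0$.

By Lie's theorem, all composition factors of a finite-dimensional $\overline\fh$-module $M$ are of the form $\Kb_\lambda$. Therefore $\Phi M$ has cohomology only in the degrees from $p$ to $q$. On such modules, $H^p\Phi$ is left exact and $H^q\Phi$ is right exact. Considering a simple submodule and a simple quotient, we see that $H^p\Phi M$ and $H^q\Phi M$ are nonzero if $M\neq0$.

Let $E$ be a finite-dimensional simple $\overline\fg$-module, and put $Z=\Psi E$. Let $a$ and $b$ be the smallest and the largest degree in which $Z$ has cohomology. The truncation triangles give
\[
H^{a+p}(\Phi Z)\cong H^p\Phi(H^aZ)\neq0,\qquad
H^{b+q}(\Phi Z)\cong H^q\Phi(H^bZ)\neq0 .
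\]
Since $\Phi Z\cong E$, we obtain $a+p=b+q=0$, so that $a=b$ and $p=q$. Shift $X$ and $Y$ so that $p=0$. Then $Z$ is a module. The functor $\Phi$ is exact on finite-dimensional modules and multiplies dimensions by $d_0$. It follows that $Z$ is simple, so that $\dim Z=1$ and $\dim E=d_0$. Taking for $E$ the trivial module, we find $d_0=1$.

This proves the last assertion, and shows that $X\Lt_BB/C_\fh$ is projective of rank one in degree zero. The same is true of $Y\Lt_AA/C_\fg$, by Lemma~\ref{lem:connection} and because $\Psi$ sends the trivial module to a one-dimensional module. Finally, a projective module of rank one over a polynomial ring is free.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tilting}}

Write $C=C_\fh$ and $X_n=X\Lt_BB/C^n$. By Lemma~\ref{lem:rankone}, the complex
\[
X\Lt_BC^n/C^{n+1}\cong X_1\Lt_{B/C}C^n/C^{n+1}
\]
has cohomology only in degree zero. By induction, so does $X_n$. We regard $X_n$ as an ordinary bimodule, and obtain exact sequences
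\[
0\to X_1\otimes_{B/C}C^n/C^{n+1}\to X_{n+1}\to X_n\to0 .
\]
Choose a generator $\xi_1$ of the right module $X_1$ and successive lifts $\xi_n\in X_n$. By the five lemma and induction, the maps $B/C^n\to X_n$, $b\mapsto\xi_nb$, are bijective. The equation
\[
a\,\xi_n=\xi_n\,\varphi_n(a),\qquad a\in A,
\]
therefore defines compatible algebra morphisms $\varphi_n\colon A\to B/C^n$. An algebra morphism sends commutators to commutators, so $\varphi_n$ factors through $A/C_\fg^n$.

In the same way, $Y_n=Y\Lt_AA/C_\fg^n$ is a free right $A/C_\fg^n$-module on an element $\eta_n$, and we obtain a morphism $\psi_n\colon B/C^n\to A/C_\fg^n$. By \eqref{eq:inverse}, there are isomorphisms of bimodules
\[
B/C^n\cong Y\Lt_AX_n\cong Y_n\otimes_{A/C_\fg^n}X_n .
\]
The right-hand side is a free right module on $\eta_n\otimes\xi_n$, and
\[
b\,(\eta_n\otimes\xi_n)=(\eta_n\otimes\xi_n)\,\varphi_n\psi_n(b).
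\]
Hence $\eta_n\otimes\xi_n$ corresponds to a unit of $B/C^n$, and $\varphi_n\psi_n$ is an inner automorphism. By symmetry, so is $\psi_n\varphi_n$. Thus every $\varphi_n$ is an isomorphism. The assertion on simple modules is contained in Lemma~\ref{lem:rankone}.\qed

\section{Linearization of filtered isomorphisms}\label{sec:linear}

In this section, the Lie algebras need not be solvable or finitely generated.

A \textbf{finite filtration} of a Lie algebra $\fg$ is a chain of subspaces
\[
\fg=F^0\fg\supset F^1\fg\supset\cdots\supset F^{c+1}\fg=0,
\qquad [F^i\fg,F^j\fg]\subset F^{i+j}\fg .
\]
Let $F^n\cU\fg$ and $F^nS\fg$ be spanned by the products $x_1\cdots x_r$ with $x_k\in F^{i_k}\fg$ and $i_1+\cdots+i_r\geq n$, the empty product being included for $n=0$. We denote the completions by $\hU\fg$ and $\hS\fg$, and we call the grading of the associated graded objects the \emph{weight}. By Lemma~\ref{lem:pbw}, the map $\pbw$ identifies the two filtrations, and $\gr\hU\fg=\cU(\gr\fg)$. No completion is taken in the directions of weight zero.

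\begin{theorem}\label{thm:linear}
Let $\fg$ and $\fh$ be Lie algebras with finite filtrations, and let $\varphi\colon\hU\fg\to\hU\fh$ be an algebra isomorphism mapping $F^n$ onto $F^n$ for all $n$. Assume that $\gr\varphi$ maps $\gr\fg$ onto $\gr\fh$, and let $\theta\colon\gr\fg\to\gr\fh$ be its restriction. Then there is an isomorphism of filtered Lie algebras $f\colon\fg\to\fh$ with $\gr f=\theta$.
\end{theorem}

\subsection{Logarithms of isomorphisms}

Let $M=F^0M\supset F^1M\supset\cdots$ be a complete and separated filtered vector space. A linear map $D\colon M\to M$ has \emph{order $n$} if $D(F^i)\subset F^{i+n}$ for all $i$. A bilinear map $m\colon M\times M\to M$ has \emph{order $n$} if $m(F^i,F^j)\subset F^{i+j+n}$ for all $i,j$. We write $m\equiv_n m'$ if $m-m'$ has order $n$.

For $D$ of order $1$ and $m$ of order $0$, put
\[
(L_Dm)(u,v)=D\,m(u,v)-m(Du,v)-m(u,Dv).
\]
The operator $L_D$ raises the order by one, so power series in $L_D$ converge. It is a sum of three commuting operators, whence
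\begin{equation}\label{eq:exp}
(e^{L_D}m)(u,v)=e^D\,m(e^{-D}u,e^{-D}v).
\end{equation}

\begin{lemma}\label{lem:log}
Let $D$ have order $1$, and let $m,m'$ be bilinear maps of order $0$ with $m\equiv_nm'$. Then
\[
e^{L_D}m\equiv_{n+1}m'\quad\Longleftrightarrow\quad L_Dm\equiv_{n+1}m'-m .
\]
\end{lemma}

\begin{proof}
Let $G(t)=(e^t-1)/t$, so that $e^{L_D}m-m=G(L_D)(L_Dm)$. The series $G$ and $1/G$ have constant term $1$. Hence $G(L_D)$ and its inverse preserve the maps of order $n$, and act on them as the identity modulo order $n+1$. Since $m'-m$ has order $n$, the equivalence follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

Call a filtered linear map $f\colon\fg\to\fh$ with $\gr f=\theta$ an \emph{$n$-approximation} if
\[
f[x,y]-[fx,fy]\in F^{i+j+n}\fh\qquad\text{for all }x\in F^i\fg,\ y\in F^j\fg .
\]
As the filtrations are finite, such a map is an isomorphism of filtered vector spaces, and it is a morphism of Lie algebras when $n$ is large. The map $\theta$ is a morphism of Lie algebras, so any linear lift of $\theta$ is a $1$-approximation. It remains to produce an $(n+1)$-approximation from an $n$-approximation $f$.

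Identify $\fh$ with $\fg$ as a filtered vector space by means of $f$. This space now carries two brackets, the bracket $b$ of $\fg$ and the bracket $b'$ of $\fh$, and $b\equiv_nb'$. By means of the two symmetrization maps, identify $\hU\fg$ and $\hU\fh$ with $M=\hS\fg$. Let $m$ and $m'$ be the resulting associative products. For $x,y\in\fg$, we have
\begin{equation}\label{eq:comm}
m(x,y)-m(y,x)=b(x,y),\qquad m'(x,y)-m'(y,x)=b'(x,y).
\end{equation}
By Lemma~\ref{lem:products}, we also have $m\equiv_nm'$.

Since $\gr\varphi=\cU(\theta)$ and $\gr f=\theta$, the map $\varphi$ becomes an endomorphism of $M$ inducing the identity on $\gr M$. Thus $D=\log\varphi$ is defined and has order $1$. By \eqref{eq:exp}, the multiplicativity of $\varphi$ means that $e^{L_D}m=m'$. Lemma~\ref{lem:log} gives
\begin{equation}\label{eq:hoch}
L_Dm\equiv_{n+1}m'-m .
\end{equation}
Evaluate \eqref{eq:hoch} on $(x,y)$ and on $(y,x)$, where $x\in F^i\fg$ and $y\in F^j\fg$, and subtract. Writing $[\,,]_m$ for the commutator of $m$ and using \eqref{eq:comm}, we get
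\begin{equation}\label{eq:CE}
D\,b(x,y)-[Dx,y]_m-[x,Dy]_m\equiv b'(x,y)-b(x,y)\pmod{F^{i+j+n+1}M}.
\end{equation}

The projection $\pi\colon S\fg\to S^1\fg=\fg$ preserves the filtrations, so it extends to $M$. As symmetrization commutes with the adjoint action, we have
\[
\pi[u,y]_m=b(\pi u,y),\qquad u\in M,\ y\in\fg .
\]
Put $E=\pi\circ D|_\fg$. This is an endomorphism of $\fg$ of order $1$. Applying $\pi$ to \eqref{eq:CE} yields
\begin{equation}\label{eq:lie}
L_Eb\equiv_{n+1}b'-b .
\end{equation}
Now apply Lemma~\ref{lem:log} in the other direction, on the space $\fg$. We obtain $e^{L_E}b\equiv_{n+1}b'$. By \eqref{eq:exp}, this says that $f\circ e^E$ is an $(n+1)$-approximation.\qed

\begin{remark}
Up to sign, $L_Dm$ is the Hochschild coboundary of $D$, and $L_Eb$ is the Chevalley--Eilenberg coboundary of $E$. The passage from \eqref{eq:hoch} to \eqref{eq:lie} is the Cartan--Eilenberg antisymmetrization followed by $\pi$. For finite-dimensional $\fg$, the dictionary of \cite[Section~5]{LS} identifies this operation, on cohomology, with taking the vector field component of a polyvector field on $\fg[1]$.
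\end{remark}

\section{The filtration associated with the nilradical}\label{sec:nilradical}

Throughout this section, $\fg$ and $\fh$ are finitely generated Lie algebras with nilpotent derived subalgebras. We show that a tower isomorphism gives rise to a map satisfying the hypotheses of Theorem~\ref{thm:linear}.

\subsection{The nilradical}

The space $W=\fg'/[\fg',\fg']$ is a module over $S(\fg/\fg')$. It is finitely generated, because $\fg'$ is generated as an ideal by the brackets of a finite set of generators of $\fg$. Put
\[
\fn=\{x\in\fg\mid x\text{ acts nilpotently on }W\},\qquad
\fl=\fg/\fn,\qquad V=\fn/[\fn,\fn].
\]
The operators by which $\fg$ acts on $W$ commute. Hence $\fn$ is a subspace containing $\fg'$, and so an ideal, and $\fl$ is a finite-dimensional abelian Lie algebra. We add a subscript $\fg$ or $\fh$ to these symbols when necessary.

\begin{lemma}\label{lem:nilradical}
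The ideal $\fn$ is the largest nilpotent ideal of $\fg$. The $S\fl$-module $V$ is finitely generated, and no nonzero element of $\fl$ acts nilpotently on it.
\end{lemma}

\begin{proof}
The finite-dimensional space $\fn/\fg'$ acts on $W$ by commuting nilpotent operators. So all sufficiently long products of elements of $\fn$ annihilate $W$. The same is then true of each tensor power $W^{\otimes i}$ and of its quotient $\gamma_i\fg'/\gamma_{i+1}\fg'$. Since $\fg'$ is nilpotent, it is true of $\fg'$. As $[\fn,\fn]\subset\fg'$, the ideal $\fn$ is nilpotent. An element of any nilpotent ideal acts nilpotently on $\fg$, and hence belongs to $\fn$.

The module $V$ is an extension of $\fn/\fg'$ by a quotient of $W$, so it is finitely generated. Suppose that $x\in\fg$ acts nilpotently on $V$. Then it acts nilpotently on each quotient $\gamma_i\fn/\gamma_{i+1}\fn$ of $V^{\otimes i}$, hence on $\fn$, and hence on $W$. Thus $x\in\fn$.
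\end{proof}

We endow $\fg$ with the finite filtration
\begin{equation}\label{eq:filtration}
F^0\fg=\fg,\qquad F^i\fg=\gamma_i\fn\quad(i\geq1),
\end{equation}
and we put $J_\fg=\fn\,\cU\fg$. This is a two-sided ideal containing $C_\fg$. The inclusions $\gamma_i\fn\subset J_\fg^i$ and $J_\fg\subset F^1\cU\fg$ show that
\[
F^n\cU\fg=J_\fg^n .
\]

\subsection{Invariance of the filtration}

A tower isomorphism $(\varphi_n)$ is called \textbf{augmented} if $\varepsilon\circ\varphi_1=\varepsilon$. Any tower isomorphism can be made augmented. Indeed, $\varepsilon\circ\varphi_1$ is given by a linear map $\lambda\colon\fg/\fg'\to\KK$. It suffices to precompose with the automorphism $x\mapsto x-\lambda(x)$ of $\cU\fg$, which preserves $C_\fg$.

\begin{proposition}\label{prop:ideal}
An augmented tower isomorphism $(\varphi_n)$ maps $J_\fg/C_\fg^n$ onto $J_\fh/C_\fh^n$. Consequently, it induces an algebra isomorphism $\varphi\colon\hU\fg\to\hU\fh$ which preserves the augmentations and maps $F^n$ onto $F^n$, for the filtrations \eqref{eq:filtration}.
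\end{proposition}

\begin{proof}
Consider the equivalence relation on the characters of $\fg$ generated by the pairs $\lambda\neq\mu$ such that $\Ext^1_{\cU\overline\fg}(\Kb_\lambda,\Kb_\mu)\neq0$. Let $\Gamma_\fg$ be the class of the zero character. An extension of two one-dimensional modules is annihilated by $C_\fg^2$, so the relation depends only on the algebra $\cU\fg/C_\fg^2$. Therefore the bijection of characters induced by $\varphi_1$ matches $\Gamma_\fg$ with $\Gamma_\fh$, and $\overline{\varphi_1}$ maps the vanishing ideal of $\Gamma_\fg$ onto that of $\Gamma_\fh$.

We compute this ideal. Let $\nu=\mu-\lambda\neq0$. The cohomology of the abelian Lie algebra $\overline\fg/\overline\fg'$ with coefficients in $\Kb_\nu$ vanishes in all degrees. So the inflation--restriction sequence gives
\[
\Ext^1_{\cU\overline\fg}(\Kb_\lambda,\Kb_\mu)=H^1(\overline\fg,\Kb_\nu)\cong\Hom_{\overline\fg}(\overline W,\Kb_\nu).
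\]
This space is nonzero exactly when $\nu\in\Supp W$. Hence $\Gamma_\fg$ is the additive group generated by $\Supp W$. In characteristic zero, the Zariski closure of this group is the linear span of $\Supp W$. By \eqref{eq:null}, its vanishing ideal is generated by $\fn/\fg'$, and so it equals $\Kb\otimes J_\fg/C_\fg$.

It follows that $\varphi_1(J_\fg/C_\fg)=J_\fh/C_\fh$. Taking preimages gives the assertion for $\varphi_n$. Since $C_\fg^n\subset J_\fg^n$, the maps $\varphi_n$ induce compatible isomorphisms $\cU\fg/J_\fg^n\to\cU\fh/J_\fh^n$, and $\varphi$ is their limit.
\end{proof}

\subsection{The associated graded isomorphism}

Regard $V$ as an abelian Lie algebra. The algebra $\cU(\fl\ltimes V)$ is equal to $SV\otimes S\fl$ as a vector space.

\begin{lemma}\label{lem:rigid}
Let $\fl$ be a finite-dimensional abelian Lie algebra, and let $V$ be a finitely generated $S\fl$-module on which no nonzero element of $\fl$ acts nilpotently.
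\begin{itemize}
\item[(i)] If $y\in V\otimes S\fl$ and $\ad y$ is locally nilpotent on $\cU(\fl\ltimes V)$, then $y\in V$.
\item[(ii)] If $P\in S\fl$ and $[P,V]\subset V$, then $P\in\KK\oplus\fl$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:null}, the set $\Supp V$ spans the dual of $\overline\fl$. We may extend scalars and assume that $\KK=\Kb$. Choose a basis $\alpha_1,\dots,\alpha_r$ of $\fl^\vee$ contained in $\Supp V$. In case (i), write $y=\sum_jv_jP_j$, where $P_j\in S\fl$ and the $v_j\in V$ are linearly independent.

We first reduce to the case $\dim V<\infty$. Given $0\neq v\in V$, choose a maximal ideal $\fm\supset\Ann v$. By Krull's intersection theorem in the localization at $\fm$, we have $v\notin\fm^kV$ for some $k$. Thus the submodules of finite codimension have zero intersection. Taking a finite intersection of them, we find a finite-dimensional quotient of $V$ in which the $v_j$ remain independent and whose support contains all the $\alpha_i$. The hypotheses on $y$ and $P$ pass to this quotient, and we replace $V$ by it.

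There are now nonzero eigenvectors $w_i\in V$ with $[d,w_i]=\alpha_i(d)w_i$ for all $d\in\fl$. Let $\sigma_i$ be the automorphism $d\mapsto d+\alpha_i(d)$ of $S\fl$, so that
\begin{equation}\label{eq:shift}
[Q,w_i]=w_i\,(\sigma_iQ-Q),\qquad Q\in S\fl .
\end{equation}
A polynomial fixed by all the $\sigma_i$ is constant, because the lattice spanned by the $\alpha_i$ is Zariski dense in $\fl^\vee$.

(i) Put $\delta=\ad y$. For $0\neq u\in\cU(\fl\ltimes V)$, let $\deg u$ be the largest integer $k$ with $\delta^ku\neq0$. If $\deg u=k$ and $\deg u'=l$, then
\[
\delta^{k+l}(uu')=\binom{k+l}{k}\,\delta^ku\,\delta^lu',\qquad \delta^{k+l+1}(uu')=0 .
\]
An enveloping algebra has no zero divisors, so $\deg(uu')=k+l$. By \eqref{eq:shift}, we have
\[
\delta w_i=w_iz_i,\qquad\text{where}\quad z_i=\sum_jv_j\,(\sigma_iP_j-P_j).
\]
If $z_i$ were nonzero, we would get $\deg w_i-1=\deg w_i+\deg z_i$, which is impossible. Hence $\sigma_iP_j=P_j$ for all $i$ and $j$, and every $P_j$ is constant.

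(ii) By \eqref{eq:shift}, each polynomial $\sigma_iP-P$ is constant. So the partial derivatives of $P$ are fixed by all the $\sigma_i$, and are therefore constant.
\end{proof}

\begin{proposition}\label{prop:graded}
Let $\Theta\colon\cU(\gr\fg)\to\cU(\gr\fh)$ be an algebra isomorphism preserving the weights and the augmentations. Then $\Theta(\gr\fg)=\gr\fh$.
\end{proposition}

\begin{proof}
The Lie algebra $\gr\fh$ has $\fl_\fh$ in weight zero and $V_\fh$ in weight one, and it is generated by these two subspaces. Dividing by the part of weight at least two gives a surjection
\[
\cU(\gr\fh)\to\cU(\fl_\fh\ltimes V_\fh)
\]
which is bijective in weights zero and one. These two components are $S\fl_\fh$ and $V_\fh\otimes S\fl_\fh$. By Lemma~\ref{lem:nilradical}, the pair $(\fl_\fh,V_\fh)$ satisfies the hypothesis of Lemma~\ref{lem:rigid}.

Let $v\in V_\fg$. The operator $\ad v$ raises the weight, so it is nilpotent on $\gr\fg$ and locally nilpotent on $\cU(\gr\fg)$. Hence $\ad\Theta(v)$ is locally nilpotent on $\cU(\gr\fh)$ and on its quotient. Lemma~\ref{lem:rigid}(i) shows that $\Theta(v)\in V_\fh$. The same argument applies to $\Theta^{-1}$, so $\Theta(V_\fg)=V_\fh$.

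Let $d\in\fl_\fg$. Then $\Theta(d)\in S\fl_\fh$ and
\[
[\Theta(d),V_\fh]=\Theta[d,V_\fg]\subset V_\fh .
\]
By Lemma~\ref{lem:rigid}(ii) and the equation $\varepsilon\Theta(d)=0$, we have $\Theta(d)\in\fl_\fh$. Since $\fl_\fg$ and $V_\fg$ generate $\gr\fg$, we conclude that $\Theta(\gr\fg)\subset\gr\fh$. The reverse inclusion follows by symmetry.
\end{proof}

\section{Application to the isomorphism problem}

We now combine the results of the previous sections. In both theorems, the implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are clear.

\begin{proof}[Proof of Theorem~B]
The Lie algebra $\fh$ is solvable, so Theorem~\ref{thm:tilting} gives (iv)$\Rightarrow$(v). Assume (v), and choose an augmented tower isomorphism. By Proposition~\ref{prop:ideal}, it induces a filtered isomorphism $\varphi\colon\hU\fg\to\hU\fh$ for the filtrations \eqref{eq:filtration}. By Proposition~\ref{prop:graded}, the map $\gr\varphi$ sends $\gr\fg$ onto $\gr\fh$. Theorem~\ref{thm:linear} then provides an isomorphism $\fg\cong\fh$.
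\end{proof}

\begin{proof}[Proof of Theorem~A]
Assume (iv). By symmetry, we may suppose that $\fh$ is solvable. By Theorem~\ref{thm:tilting}, the composition factors of the adjoint representation of $\overline\fg$ are one-dimensional. Hence $\fg$ is solvable as well. In characteristic zero, $\fg'$ and $\fh'$ are then nilpotent, and Theorem~B applies.
\end{proof}

For the implication (ii)$\Rightarrow$(i) of Theorem~A, only the solvable Lie algebra needs to be assumed finite-dimensional, since the Gelfand--Kirillov dimension of $\cU\fg$ is $\dim\fg$.

\begin{corollary}\label{cor:quotient}
Let $\fg$ and $\fh$ be arbitrary finite-dimensional Lie algebras. If the algebras $\cU\fg$ and $\cU\fh$ are isomorphic, then so are the largest solvable quotients of $\fg$ and $\fh$.
\end{corollary}

\begin{proof}
The largest solvable quotient of $\fg$ is $\fg/\mathfrak p$, where $\mathfrak p=\bigcap_n\gamma_n\fg'$. Since $\gamma_n\fg'\subset C_\fg^n$, we have $\cU(\fg/\mathfrak p)/C_{\fg/\mathfrak p}^n=\cU\fg/C_\fg^n$ for all $n$. An isomorphism $\cU\fg\cong\cU\fh$ preserves the commutator ideals, so it gives a tower isomorphism between the two solvable quotients. Now apply Theorem~B.
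\end{proof}

\begin{example}\label{ex:three}
For $t\in\KK\setminus\{0,-1\}$, let $\fg_t$ be spanned by $d,x,y$, with $[d,x]=x$, $[d,y]=ty$ and $[x,y]=0$. Then $\fg_t\cong\fg_s$ only if $s=t^{\pm1}$. On the other hand, the completion of $\cU\fg_t$ at the augmentation ideal is $\KK[[d]]$ for every $t$, and the Chevalley--Eilenberg algebra is quasi-isomorphic to an exterior algebra on one generator. So neither of these invariants can replace the tower in condition (v).
\end{example}

\begin{remark}\label{rem:levi}
Theorem~\ref{thm:linear} holds in the presence of a Levi factor, but Proposition~\ref{prop:graded} does not. Let $\fg=(\mathfrak{sl}_2\ltimes\mathfrak{sl}_2^\vee)\oplus\KK z$, with $z$ central, and let $x_a\in\mathfrak{sl}_2$ and $v^a\in\mathfrak{sl}_2^\vee$ be dual bases. The element $c=\sum_av^ax_a$ is central in $\cU\fg$. Both $z$ and $c$ have weight one for the filtration defined by the nilradical. Hence $z\mapsto z+c$ defines a graded, augmented automorphism of $\cU\fg$ which does not preserve $\fg$.
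\end{remark}

\appendix

\section{The filtered Poincar\'e--Birkhoff--Witt theorem}

This appendix contains two standard properties of the map
\[
\pbw\colon S\fg\to\cU\fg,\qquad
x_1\cdots x_r\mapsto\frac1{r!}\sum_{\sigma\in S_r}x_{\sigma(1)}\cdots x_{\sigma(r)} .
\]
By the Poincar\'e--Birkhoff--Witt theorem, it is an isomorphism of $\fg$-modules, natural in $\fg$.

\begin{lemma}\label{lem:pbw}
If $\fg$ has a finite filtration, then $\pbw(F^nS\fg)=F^n\cU\fg$, and the natural map $\cU(\gr\fg)\to\gr\cU\fg$ is an isomorphism of algebras.
\end{lemma}

\begin{proof}
The inclusion $\pbw(F^nS\fg)\subset F^n\cU\fg$ is clear. Let $x_k\in F^{i_k}\fg$, with $i_1+\cdots+i_r\geq n$. In $\cU\fg$, the product $x_1\cdots x_r$ differs from its symmetrization by shorter products of the same type, because $[F^i\fg,F^j\fg]\subset F^{i+j}\fg$. The reverse inclusion follows by induction on $r$. The symmetrization maps of $\gr\fg$ and $\fg$ now identify the natural map with $S(\gr\fg)\to\gr S\fg$. The latter is bijective, as one sees by splitting the filtration of $\fg$.
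\end{proof}

\begin{lemma}\label{lem:products}
Let $b$ and $b'$ be two Lie brackets of order $0$ on a finitely filtered vector space $\fg$, and let $m$ and $m'$ be the products on $\hS\fg$ obtained from the two enveloping algebras by symmetrization. If $b\equiv_nb'$, then $m\equiv_nm'$.
\end{lemma}

\begin{proof}
Compute the product of $x_1\cdots x_r$ and $y_1\cdots y_s$ in the case of the free Lie algebra on the letters $x_k,y_l$. The result is a finite linear combination of symmetric products of iterated brackets, in which every letter occurs exactly once. By naturality, the same formula expresses $m$ in terms of $b$, and $m'$ in terms of $b'$. Replace the occurrences of $b$ by $b'$ one at a time. Each replacement changes the result by an expression containing $b'-b$, which has order $n$, while all the other operations involved have order $0$. This proves the claim on $S\fg$, and it extends to $\hS\fg$ by continuity.
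\end{proof}

\end{document}
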